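\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\hG}{\widehat G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}
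\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Transcendence of isostokes deformations]
{A Hermite--Lindemann theorem\\ for isostokes deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a Fuchsian system solved by $G$-functions and deform its irregular type
at infinity away from zero, keeping the monodromy fixed and the Stokes
matrices trivial. Suppose that the new irregular type is algebraic, with
regular leading term, and that the new system has Galois group $SL(N)$. We
prove that this system cannot be defined over the algebraic numbers. The rank
and the order of the pole are arbitrary. This gives transcendence theorems for
the Cauchy data, at every non-zero algebraic point, of a class of third and
fifth Painlev\'e transcendents regular at the origin.
\end{abstract}

\maketitle
\tableofcontents

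\section*{Introduction}

Jimbo, Miwa and Ueno~\cite{JMU} showed that the irregular type of a connection
can be varied while its monodromy and Stokes matrices are held fixed.
Boalch~\cite{Boalch} extended this to reductive groups. Fedorov~\cite{Fedorov},
whose term \emph{isostokes deformation} we use, described the deformation
algebraically on any curve: to first order it is a meromorphic gauge
transformation. So it is the flow of an algebraic vector field, defined over a
number field when the initial data are. The third and fifth Painlev\'e
equations are the simplest examples. We ask whether the flow for a non-zero
algebraic time can take an algebraic point to an algebraic point.

For classical functions, such questions are answered by the theorems of
Hermite--Lindemann, Schneider and Lang~\cite{Lang}, which use a group law, and
by the theorem of Siegel and Shidlovskii~\cite{Siegel,Shidlovskii}, which uses
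linearity. Nesterenko's method, put in geometric form in~\cite{Fonseca},
treats curves of modular type. For a general leaf of finite order one has the
Schneider--Lang criterion (see~\cite{Gasbarri,Herblot} for geometric
versions). It bounds the number of points of the leaf over a given number
field, but says nothing about a given point. We know of no earlier
transcendence theorem at a prescribed point for a non-classical solution of a
Painlev\'e equation.

We prove such a theorem, in any rank and for any order of the pole, for the
leaves issuing from Fuchsian systems solved by $G$-functions
(Theorem~\ref{main}). Here is a special case. Let $u$ be the solution of the
radial sine-Gordon equation
\[
u''+\frac{u'}{x}+\sin u=0,\qquad u(0)=u_0,\quad u'(0)=0,
\]
where $e^{iu_0}$ is algebraic and different from $\pm1$. Then at every
algebraic point $x\ne0$ where $u$ is regular, at least one of the numbers
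$e^{iu(x)}$ and $u'(x)$ is transcendental. This is a non-linear counterpart of
Siegel's theorem on the Bessel function $J_0$.

The proof takes several ideas from earlier work. We estimate an interpolation
determinant, as in Laurent~\cite{Laurent}, by means of a filtration, as in
Bost~\cite{Bost}. The use of all conjugates of a function, and of truncated
Taylor series to save denominators, goes back to Chudnovsky~\cite{Chudnovsky}.
Weighted jets along a transcendental curve, and the passage from an inequality
for algebraic curves to interpolation by way of nefness, are used in the same
way in~\cite{OpenAI}. Pl\"ucker coordinates and determinants of loops come
from the theory of $\tau$-functions~\cite{SW,Widom,CGL}. The new point is that
these coordinates, used as auxiliary functions, make the archimedean gain
balance the $p$-adic loss. This removes the dependence on the degree of the
number field.

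Section~\ref{smain} contains the statements and an outline. In \S\ref{sleaf}
we choose coordinates and collect arithmetic properties of the leaf. The two
main steps are an interpolation theorem (Proposition~\ref{interp} in
\S\ref{sinterp}) and the construction of a tube around the leaf at almost
every place (Proposition~\ref{tube} in \S\ref{stube}). They are combined in
\S\ref{sproof}. The last section treats the Painlev\'e equations.

\section{Main results}\label{smain}

\subsection{Systems with trivial Stokes data}
We identify a system $Y'=AY$ of rank $N\ge2$ with its matrix $A(z)$. The gauge
action is written $g[A]=g'g^{-1}+gAg^{-1}$. Let $T\subset SL(N)$ be the
diagonal torus. Fix a Fuchsian system
\[
A^0(z)=\sum_{i=1}^l\frac{A^0_i}{z-a_i},\qquad \tr A^0_i=0,
\]
such that $\Lambda=\sum A_i^0$ is diagonal. We assume throughout that
\begin{equation}\label{nonres}
\text{none of }\ad A^0_1,\dots,\ad A^0_l,\ \ad\Lambda
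\text{ has a non-zero integer eigenvalue.}
\end{equation}
There is then a unique fundamental solution $\Gamma_0(z)z^\Lambda$ with
$\Gamma_0=1+O(1/z)$ holomorphic at infinity.

Fix also an \emph{irregular type} $Q(z)=Q_rz^r+\dots+Q_1z$, $r\ge1$. Here the
$Q_j$ are traceless diagonal matrices, and $Q_r$ has distinct eigenvalues. We
look for a matrix $\Gamma_t=1+O(1/z)$, holomorphic at infinity, such that
\begin{equation}\label{birk}
F_t=\Gamma_te^{tQ}\Gamma_0^{-1}\quad\text{is an entire function of }z.
\end{equation}
This is a Birkhoff factorization problem. It has a unique solution for $t$
outside a closed discrete set $\Theta\not\ni0$, and the solution is
meromorphic in $t\in\C$ (see~\cite{Malgrange,SW}). By Liouville's theorem
$\det\Gamma_t=\det F_t=1$. Put
\[
A(z,t)=F_t[A^0]=\Gamma_t[\,tQ'+\Lambda/z\,].
\]
This matrix is rational in $z$, with simple poles at the $a_i$ and irregular
type $tQ$ at infinity. Its formal solution $\Gamma_tz^\Lambda
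e^{tQ}=F_t\Gamma_0z^\Lambda$ converges, and the monodromy of this solution
does not depend on $t$. So $A(z,t)$ is the isostokes deformation of $A^0$ with
trivial Stokes matrices.

\subsection{The transcendence theorem}
Recall that a \emph{$G$-function} is a power series over a number field that
satisfies a linear differential equation with polynomial coefficients, and for
which the conjugates and the common denominator of the first $j$ coefficients
grow at most exponentially in $j$.

\begin{theorem}\label{main}
Assume that
\begin{enumerate}
\item[(a)] the points $a_i$ and the entries of the $A_i^0$ and $Q_j$ are
algebraic;
\item[(b)] $\Lambda$ is rational, and the entries of $\Gamma_0$ are
$G$-functions of $1/z$;
\item[(c)] the monodromy matrices of $\Gamma_0z^\Lambda$ and the matrices
$e^{cQ_j}$, $c\in\C$, generate a Zariski dense subgroup of $SL(N)$.
\end{enumerate}
Let $t\notin\Theta$ be a non-zero algebraic number. Then $A(z,t)$ is not
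conjugate, by a constant matrix, to a matrix with entries in $\Qbar(z)$.
\end{theorem}

Condition (b) holds for Gauss--Manin systems over $\Qbar$, in particular for
systems with finite monodromy~\cite{Andre}. Condition (c) holds for every $Q$
if the monodromy of $A^0$ is Zariski dense. Some condition of this kind is
needed: if $A^0$ is diagonal, then $A(z,t)=A^0+tQ'$.

\begin{remark}
For connections of rank one on a curve of positive genus, the same
construction gives the exponential map of the universal vector extension of
the Jacobian. The corresponding transcendence statement is Lang's form of the
Hermite--Lindemann theorem~\cite{Lang}. This explains our title.
\end{remark}

\subsection{Painlev\'e transcendents}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Take $N=2$,
$Q=z\sigma_3$ and two poles, so that
\begin{equation}\label{pv}
A(z,t)=t\sigma_3+\frac{A_1(t)}z+\frac{A_2(t)}{z-1}.
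\end{equation}
The function $h(t)=\tr\bigl((t\sigma_3+A_1)A_2\bigr)$ is, up to elementary
normalizations, a solution of the $\sigma$-form of the fifth Painlev\'e
equation. Solutions regular at the origin are studied in~\cite{KO}.

\begin{corollary}\label{corV}
Suppose that $A_1^0,A_2^0$ have algebraic entries and that
$A^0_1,A^0_2,\Lambda$ have rational eigenvalues. Suppose that the monodromy
group is not contained in the upper triangular, the lower triangular, or the
monomial matrices. Then at every non-zero algebraic $t\notin\Theta$, at least
one of $h(t)$, $h'(t)$ is transcendental.

In particular, let $\gamma\ne0$ be algebraic, and let
\[
D(t)=\det\left(1-\gamma\,\frac{\sin t(x-y)}{x-y}\right)_{L^2(0,1)}.
\]
If $t\neq0$ is algebraic and $D(t)\ne0$, then at least one of $D'(t)/D(t)$,
$D''(t)/D(t)$ is transcendental.
\end{corollary}

The next equation is the third Painlev\'e equation for $e^\phi$.

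\begin{corollary}\label{corIII}
Let $\kappa\in\Q\setminus\Z$, and let $\phi$ be a solution of
\begin{equation}\label{piii}
(t\phi')'=2t\sinh2\phi-(2+4\kappa)\sinh\phi
\end{equation}
holomorphic at $0$, with $e^{\phi(0)}$ algebraic and $\sinh2\phi(0)\ne0$. If
$\phi$ continues analytically to an algebraic point $t\ne0$, then at least one
of $e^{\phi(t)}$, $\phi'(t)$ is transcendental.
\end{corollary}

The example in the Introduction is $u(x)=-2i\phi(ix/2)$ with $\kappa=-1/2$.

\begin{remark}
We do not prove that a specified one of the two numbers is transcendental. The
theorem does not cover leaves with non-trivial Stokes matrices, nor the value
$\gamma=1/\pi$ that gives the gap probability of random matrix theory.
\end{remark}

\subsection{Outline of the proof}
Suppose that the leaf has algebraic points at $t=0$ and $t=1$, over a field of
degree $d$. Let $P$ be large. Our auxiliary functions are forms of degree $L$
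in minors of size $O(P)$ built from the formal solution. They have degree
$O(LP^2)$ on the moduli space, but their poles along the leaf have order only
$O(L)$. The $\tau$-function clearing these poles has order at most two. So the
Schwarz lemma can be used on the disc $|t|\le P$, and a zero of order $s$ at
the origin gains $P^{-s}$ at \emph{every} archimedean place.

We give the directions transversal to the leaf a weight $w$ comparable to $P$.
Only the first $w$ Taylor coefficients of the leaf then matter, and
denominators cost about $w^s$. The gain and the cost cancel. The second
algebraic point gives a further gain at one place, and this is a contradiction
however large $d$ is. For this to work, $s$ must be much larger than $LP^2$ on
average, and the estimates must hold for transversal derivatives too. These
are the purposes of Propositions~\ref{interp} and~\ref{tube}.

\section{The phase space and the leaf}\label{sleaf}

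\begin{convention}
Until the end of \S\ref{sproof} we assume that Theorem~\ref{main} is false.
Rescaling $Q$, we may assume that it fails at $t=1$.

Let $K\subset\C$ be a sufficiently large number field, $d$ its degree, and
$v_0$ the place given by the inclusion. Absolute values $|\cdot|_v$ extend the
usual ones on $\Q$, and $d_v=[K_v:\Q_v]/d$. We write $\C_v$ for the completed
algebraic closure of $K_v$, and $p$ for the residue characteristic of a finite
place. Let $S$ be a finite set of places containing the archimedean ones. We
take it so large that the finitely many fixed non-zero numbers occurring below
are units outside $S$. The letters $C,c$ denote positive constants depending
only on the data of the theorem and on $K$. They never depend on $v$ or on the
parameters $P,L,\mu$ introduced later.
\end{convention}

For a Laurent series $f$ in $z$, let $f_+$ be the part of degree $\ge0$ and
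$f_-=f-f_+$. An annulus $\rho\le|z|_v\le\rho'$ gives a Banach algebra
$\fB=\fB_+\oplus\fB_-$ of matrix series, with norm
$\sum_j|f_j|\max(\rho^j,\rho'^j)$. At a finite place the sum is replaced by
the maximum. If $\|\Phi-1\|\le1/4$, iteration of
\begin{equation}\label{iter}
\Gamma=1-\bigl(\Gamma(\Phi-1)\bigr)_-
\end{equation}
gives $\Gamma\in1+\fB_-$ with $\Gamma\Phi\in\fB_+$. Both $\Gamma$ and
$\Gamma\Phi$ are analytic in $\Phi$ and lie within $2\|\Phi-1\|$ of~$1$.

\subsection{Formal solutions}
Let $g=1+g_1z^{-1}+\dots+g_{r-1}z^{1-r}$, where the $g_j$ have zero diagonal.
Every formal system of irregular type $tQ$ can be written uniquely as
\begin{equation}\label{formal}
a=t(gQ'g^{-1})_++\sum_{j\ge1}b_jz^{-j}.
\end{equation}
It has a unique formal solution $\hG z^{\Lambda'}e^{tQ}$ with $\hG=1+O(1/z)$
and $\Lambda'$ diagonal. Regard $t$ and the entries of $g_j$ as variables of
weight one, and the entries of $b_j$ as variables of weight $j$. The
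\emph{$v$-length} of a polynomial is the sum of the absolute values of its
coefficients.

\begin{lemma}\label{heights}
There is an integer $c$ with the following property. If $G_j$, $j\ge1$, is an
entry of the coefficient of $z^{-j}$ in $\hG^{\pm1}$, then $j!\,t^{cj}G_j$ is
a polynomial of weight at most $cj$. Its coefficients are integral outside
$S$, and its $v$-length is at most $(2j)^{cj}$ for $v\in S$.
\end{lemma}

\begin{proof}
Write $a=tz^{r-1}\sum_{j\ge0}\bar a_jz^{-j}$, so that $\bar a_0=rQ_r$. We
solve $a=\hat g[\mathsf d]$, where $\hat g=\sum_{j\ge0} g_jz^{-j}$ has $g_0=1$
and off-diagonal $g_j$ for $j>0$, and $\mathsf d=tz^{r-1}\sum\mathsf
d_jz^{-j}$ is diagonal. The equations are $\mathsf d_0=\bar a_0$ and
\begin{equation}\label{rec}
[\bar a_0,g_j]-\mathsf d_j=\sum_{0<i<j}g_i\mathsf d_{j-i}
-\sum_{0<i\le j}\bar a_ig_{j-i}-\frac{j-r}{t}\,g_{j-r}.
\end{equation}
For $j<r$ they return the given $g_j$. We divide only by $t$ and by
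differences of eigenvalues of $\bar a_0$. By induction, $t^jg_j$ and
$t^j\mathsf d_j$ are $S$-integral polynomials of weight $O(j)$. For $j\le j_0$
their lengths $u_j$ satisfy
\[
u_j\le Cj_0\Bigl(1+\sum_{0<i<j}(u_i+u_iu_{j-i})\Bigr).
\]
Comparison with the Catalan recursion gives $u_j\le(C'j_0)^{2j}$. Finally,
\[
\hG=\hat g\exp\Bigl(-t\sum_{j\ge1}\mathsf d_{j+r}z^{-j}/j\Bigr),
\]
and the denominators in the coefficient of $z^{-j}$ of the exponential divide
$j!$. The same reasoning applies to $\hG^{-1}$.
\end{proof}

\subsection{Two slices}
Let $\cV$ be the affine space of tuples $x=(g,A_1,\dots,A_l)$ with traceless
$A_i$. A point $(t,x)$ represents the system
\[
A=t(gQ'g^{-1})_++\sum_i\frac{A_i}{z-a_i}.
\]
The family $A(z,t)$ gives a meromorphic curve $x(t)$ in $\cV$, which we call
the \emph{leaf}. Its component $g$ is
$\Gamma_t(\operatorname{diag}\Gamma_t)^{-1}$ modulo $z^{-r}$, so $x(t)$ is
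holomorphic at $0$. Differentiating~\eqref{birk}, we find
\begin{equation}\label{ode}
\partial_t\hG=-(\hG Q\hG^{-1})_-\hG,\qquad
\partial_tA_i=\bigl[(\hG Q\hG^{-1})_+(a_i),A_i\bigr],
\end{equation}
where $\hG=\Gamma_t$. By Lemma~\ref{heights}, the leaf satisfies a
$T$-equivariant differential equation with right-hand side in
$K[t^{\pm1},x]$.

For $t\notin\Theta\cup\{0\}$, the differential Galois group of $A(z,t)$
contains the monodromy and the exponential torus. By (c) it is $SL(N)$. Hence
the system is irreducible, and so is the induced system $\End^0$ on traceless
matrices.

Associate with $x\in\cV$ a graph on $\{1,\dots,N\}$, with an arrow $a\to b$
whenever some $g_j$ or $A_i$ has a non-zero $(a,b)$ entry. The graph of $x(1)$
is strongly connected, by irreducibility. The graph of $x(0)$, even without
the arrows coming from $g$, is connected as an undirected graph. Indeed,
otherwise a non-scalar diagonal matrix would commute with $A^0$, and by
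uniqueness with $\Gamma_0$, $\Gamma_1$ and $A(z,1)$.

For $i=0,1$ choose $N-1$ coordinates that are non-zero at $x(i)$ and form a
spanning tree. Setting them equal to $1$ defines a slice $V_i\cong\Aff^k$ for
the action of $T$, where $k=\dim\cV-N+1$. Let
\[
y^i(t)=\sum_{j\ge0}y^i_j\,(t-i)^j
\]
be the projection of the leaf to $V_i$ along the $T$-orbits. By our
assumption $A(z,1)$ is conjugate to a matrix over $\Qbar(z)$. Diagonalizing
the leading term of that matrix, we see that the conjugation can be made by an
element of $T$. So we may assume that $y^1(1)\in V_1(K)$. Put $o=(1,y^1(1))$.

The algebra $K[\cV]^T$ is generated by products of coordinates along cycles of
length at most $N$. By strong connectivity,
\begin{equation}\label{roots}
\text{every root is the weight of a monomial not vanishing at }x(1).
\end{equation}
Therefore the coordinates on $V_1$ are quotients of invariants, with
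denominators not vanishing at $x(1)$. So $\Aff^1\times V_1$ and
$\Aff^1\times\cV/\!/T$ are isomorphic in a Zariski neighbourhood of $o$.

\subsection{Arithmetic of the leaf}

\begin{lemma}\label{taylor}
The series $y^0,y^1$ have coefficients in $K$ and positive radius of
convergence at every place. For $v\notin S$, the vector $j!\,y^1_j$ is
$v$-integral, and $y^0_j$ is $v$-integral if $p>C(j+1)$.
\end{lemma}

\begin{proof}
Equation~\eqref{ode} descends to a rational vector field $\partial$ on
$\Aff^1\times V_1$, regular at $o$, and $j!\,y^1_j=(\partial^jy)(o)$. With
Cauchy's theorem this proves the claims about $y^1$.

For $y^0$, apply~\eqref{iter} to $\Phi=\Gamma_0e^{tQ}\Gamma_0^{-1}$. Then
$\Gamma_t=\Gamma\Gamma_0$. This proves convergence for small $t$. It also
shows that the coefficient of $t^jz^{-i}$ in $\Gamma_t$ is a polynomial over
$\Z[1/j!]$ in the entries of $Q$ and of the first $i+rj$ coefficients of
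$\Gamma_0$. The recursion for the $n$-th coefficient of $\Gamma_0$ divides
only by the eigenvalues of $n+\ad\Lambda$. These are non-zero rational numbers
with bounded denominator and numerator $O(n)$. Finally, $x(t)$ is a fixed
polynomial in $t$ and finitely many coefficients of $\Gamma_t$, because the
residues $A_i$ are fixed linear combinations of the first $l$ coefficients of
$A_-$.
\end{proof}

We use the following facts about $G$-functions; see~\cite[Chapters III, IV,
VII, VIII]{DGS} and~\cite[Chapters IV, VI]{Andre}. For a system over
$K(\zeta)$, let $R_v\le1$ be the radius of convergence of its solutions at the
$v$-adic generic point, truncated at $1$. For almost all $v$ we have $R_v\ge
p^{-1/(p-1)}$.
\begin{enumerate}
\item[(G1)] The minimal equation of a non-zero $G$-function satisfies
$\sum_vd_v\log(1/R_v)<\infty$ (Chudnovsky, Bombieri, Andr\'e). Hence so does
any system with a fundamental matrix of $G$-functions. Such equations have
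only regular singular points (Katz).
\item[(G2)] Let $\sum Y_j\zeta^j$, $Y_0=1$, solve a system of rank $N$ that is
regular at $\zeta=0$. Then, for almost all $v$ and all $j\geq1$, we have
$|Y_j|_v\le j^{N-1}R_v^{-j}$ (Dwork--Robba).
\end{enumerate}

\begin{lemma}\label{gfun}
For $v\notin S$ there are numbers $1\le\varrho_v\le p^{C/p}$ with $\sum_v
d_v\log\varrho_v<\infty$, such that the coefficient of $z^{-j}$ in
$\Gamma_0^{\pm1}$ has absolute value at most $(j+1)^C\varrho_v^{\,j+C}$.
\end{lemma}

\begin{proof}
Let $q$ be a denominator of $\Lambda$, and $\zeta=z^{-1/q}$. If $\Gamma_*$ is
a sufficiently long truncation of $\Gamma_0$, then
$z^{-\Lambda}\Gamma_*^{-1}\Gamma_0z^\Lambda=1+O(\zeta)$. This is a matrix of
$G$-functions, and it solves a system over $K(\zeta)$ that is regular at
$\zeta=0$. Apply (G1) and (G2), and put $\varrho_v=R_v^{-q}$. For the inverse
use $\det\Gamma_0=1$.
\end{proof}

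\begin{lemma}\label{nonalg}
The series $y^1(t)$ is not algebraic over $\C(t)$.
\end{lemma}

\begin{proof}
Otherwise all invariants of $x(t)$ are algebraic and meromorphic on $\C$, so
they are rational. By~\eqref{roots} $y^0(t)$ is rational, and by
Lemma~\ref{taylor} it is defined over $K$. Take a small rational $t_*\ne0$.
The system represented by $(t_*,y^0(t_*))$ is defined over $K$. Its formal
solution $\hG$ converges at every archimedean place, since there it is
$T$-conjugate to the factor given by~\eqref{iter}.

The matrix $\hG Q_r\hG^{-1}=\hat gQ_r\hat g^{-1}$ is a non-zero solution of
$\End^0$. By~\eqref{rec} its denominators grow at most exponentially, so its
entries are $G$-functions. Since $\End^0$ is irreducible, it is equivalent to
the minimal equation of any non-zero entry. By (G1) it is regular singular.
This is false, because it has the exponential factors of $t_*\ad Q$ at
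infinity.
\end{proof}

\section{Pl\"ucker coordinates and interpolation}\label{sinterp}

\subsection{The auxiliary functions}
Let $G=1+O(1/z)$ be a matrix series. Consider the linear map sending a row
vector $f$ of polynomials of degree $<n$ to the coefficients of $z^j$,
$-2n\le j<n$, in $fG$. Denote its matrix by $\mathbf T_n(G)$. Let $c$ be as in
Lemma~\ref{heights}. A constant $c_0\ge N$ will be fixed in the proof of
Lemma~\ref{diag}.

\begin{definition}
A \emph{Pl\"ucker coordinate of index $n$} is a maximal minor of
$(3n)!\,t^{3cn}\mathbf T_n(G)$, where $G$ is $\hG$ or the transpose of
$\hG^{-1}$. It is a polynomial on $\Aff^1\times\cV$. We let $\cA_P$ be the set
of $T$-invariant products
\[
t^j\,\mathfrak m\,\pi_1\cdots\pi_e,\qquad 0\le j\le P^2,\quad 0\le e\le N,
\]
where $\mathfrak m$ is a monomial of degree at most $c_0$ on $\cV$, and the
$\pi_i$ are Pl\"ucker coordinates of index at most $P$.
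\end{definition}

The sets $\cA_P$ increase with $P$. By Lemma~\ref{heights}, every $f\in\cA_P$
is $S$-integral and satisfies
\begin{equation}\label{size}
\deg f\le CP^2,\qquad \text{$v$-length of }f\le e^{CP^2\log P}\quad(v\in S).
\end{equation}

\subsection{Functions vanishing on the diagonal}

\begin{lemma}\label{diag}
For large $P$ there are finitely many polynomials $\Phi(t,y,\tilde y)$ on
$\Aff^1\times V_1\times V_1$, each a linear combination of products
$f(t,y)\tilde f(t,\tilde y)$ with $f,\tilde f\in\cA_P$, such that
\begin{enumerate}
\item[(a)] every $\Phi$ vanishes to order at least $P$ along $y=\tilde y$;
\item[(b)] if $(t,y)\ne(t,\tilde y)$ are points over $\C[[s]]$, both reducing
to $o$, then some $\Phi(t,y,\tilde y)$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A,\tilde A$ be two systems, with formal solutions $\hG,\widetilde G$. Put
$m=\lfloor P/(N-1)\rfloor+c_1$, where $c_1$ is a large constant. Then $m\le2P$
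for large $P$. To a polynomial matrix $X$ of degree $<P$ assign the
off-diagonal entries of the coefficients of $z^j$, $-m\le j<P$, in
\[
Z=\widetilde G^{-1}X\hG .
\]
The source of this linear map has dimension $N^2P$. The dimension of the
target is larger by a bounded amount.

Consider a maximal minor, at first with independent times in $A$ and $\tilde
A$. The map factors through $X\mapsto X\hG$. By the Cauchy--Binet formula, the
minor lies, as a function of $A$ and up to a power of the time, in the span of
products of $N$ Pl\"ucker coordinates of index $P$. The same holds for $\tilde
A$, so the minor lies in the tensor product of these spans. It is an
eigenvector of $T\times T$. This group acts with determinant one on the source
and on the target, and the minor omits boundedly many coordinates of the
target. So its weight is bounded independently of $P$. By~\eqref{roots} we can
make it invariant by multiplying it by monomials of bounded degree that do not
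vanish at $x(1)$. We let $c_0$ exceed these degrees. Setting the two times
equal gives the $\Phi$.

For $y=\tilde y$ the kernel of our map contains the scalar polynomials, which
form a space of dimension $P$. This proves (a).

Suppose that all minors vanish at a pair as in (b). Then there is $X\ne0$ in
the kernel. Put $\nabla X=X'-\tilde AX+XA$ and
\[
X_j=\Bigl(\prod_i(z-a_i)\cdot\nabla\Bigr)^jX,\qquad 0\le j<N^2.
\]
The determinant of these $N^2$ vectors is a polynomial in $z$. We estimate it
at infinity as in Shidlovskii's lemma. In terms of $Z$, the operator $\nabla$
acts on each entry separately. The diagonal entries of $Z$ are $O(z^P)$ and
the others are $O(z^{-m})$. So the determinant is $O(z^{NP-N(N-1)m+C})$, with
$C$ independent of $c_1$. For large $c_1$ it is zero. Thus $\nabla$ has a
proper non-zero submodule over $\C((s))(z)$.

Saturate this submodule for the $s$-adic Gauss valuation and reduce modulo
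$s$. We get a submodule of the same rank in $\End=1\oplus\End^0$ at the point
$o$. Its rank is therefore $1$ or $N^2-1$. Duality exchanges $A$ and $\tilde
A$, so we may assume that the rank is $1$. Choose a generator, again called
$X$, with coprime polynomial entries and with coefficients in $\C[[s]]$ not
all divisible by $s$. Write $\nabla X=fX$. The reduction of $X$ is a non-zero
scalar polynomial, so $\det X\ne0$. Since $A$ and $\tilde A$ are traceless,
$Nf=(\det X)'/\det X$.

The entries of $X$ have no common zero, so the finite poles of $f$ are among
the $a_i$. Hence $\det X=\mathrm{const}\cdot\prod(z-a_i)^{m_i}$, and reduction
shows that $N$ divides $m_i$. Taking residues gives
\[
X(a_i)A_i-\tilde A_iX(a_i)=(m_i/N)X(a_i).
\]
Reducing the characteristic polynomial of the operator on the left, we see
that the integer $m_i/N$ is an eigenvalue of $\ad A_i^0$. By~\eqref{nonres},
$m_i=0$. So $\nabla X=0$.

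It follows that $Z$ is diagonal, with entries $\mathrm{const}\cdot z^{n_a}$.
The integers $n_a$ are the differences of the formal exponents of $\tilde A$
and $A$. They vanish modulo $s$, so they are zero. Thus the polynomial
$X=\widetilde GZ\hG^{-1}$ is a constant diagonal matrix. The two points of the
slice are then $T$-conjugate, hence equal. This proves (b).
\end{proof}

\subsection{Weighted jets}
Let $\mu$ be a positive integer, and put
\[
w_1=32\mu^2P,\qquad w_0=2d\,w_1,\qquad B=\frac{PL}{64\mu},
\qquad\text{so that}\quad Bw_1=\frac{\mu LP^2}2 .
\]
Let $\bar y^i$ be the Taylor polynomial of $y^i$ of degree $w_i$. For a
$T$-invariant polynomial $\sigma$ on $\Aff^1\times\cV$, restricted to
$\Aff^1\times V_i$, write
\begin{equation}\label{forms}
\sigma\bigl(t,\bar y^i(t)+u\bigr)=\sum_{s,\beta}
\ell_{i,s,\beta}(\sigma)\,(t-i)^su^\beta .
\end{equation}
The \emph{level} of the linear form $\ell_{i,s,\beta}$ is $s/w_i+|\beta|$. Let
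$W$ be the span of the products of $L$ elements of $\cA_P$.

\begin{proposition}\label{interp}
Fix $\mu$. There are infinitely many $P$ such that, for all sufficiently large
and divisible $L$, the forms $\ell_{1,s,\beta}$ of level $<B$ are linearly
independent on $W$.
\end{proposition}

\begin{proof}
Let $X_P$ be the projective closure of $\Aff^1\times\cV/\!/T$ in the embedding
with homogeneous coordinates $\cA_P$. Near $o$ it coincides with $\Aff^1\times
V_1$. Let $\mathfrak a=((t-1)^{w_1},u_1,\dots,u_k)$, an ideal supported at
$o$. On the blow-up of $\mathfrak a$, let $E$ be the exceptional divisor and
$H$ the pullback of a hyperplane. Put $\epsilon=1/(32\mu)$.

It is enough to show that $H-\epsilon PE$ is nef for infinitely many $P$.
Indeed, $H-\epsilon'E$ is ample for small $\epsilon'>0$, so $H-\frac12\epsilon
PE$ is then ample. Serre vanishing gives $H^1(X_P,\mathfrak a^B(L))=0$ for
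large divisible $L$ (see~\cite[Lemma~5.4.24]{Lazarsfeld}). Also
$H^0(X_P,\mathcal O(L))=W$ for large $L$. So $W$ maps onto $\mathcal
O/\mathfrak a^B$, which has the monomials of level $<B$ as a basis.

Only strict transforms of irreducible curves $Y\subset X_P$ through $o$ can
violate nefness. Suppose that $t=1$ on $Y$. By Lemma~\ref{diag}, some
$\Phi(1,y,y^1(1))$ is a hyperplane section that does not contain $Y$ and has
multiplicity at least $P$ at $o$. Then $H\cdot Y\ge P\,E\cdot Y$, as required.

Now let $t$ have degree $n>0$ on $Y$. Then $Y$ defines $n$ points
$\eta_1,\dots,\eta_n$ of $V_1$ over the field of Puiseux series in $t-1$. Put
\[
e_j=\min\bigl(w_1,\max(0,\ord(\eta_j-y^1))\bigr),\qquad
e_P(Y)=\frac1n\sum_je_j,\qquad h_P(Y)=\frac{H\cdot Y}n .
\]
Then $E\cdot Y=n\,e_P(Y)$. Also $h_P(Y)\ge P^2$, since $\cA_P$ contains $1$
and $t^{P^2}$. Call $Y$ \emph{$P$-bad} if $h_P(Y)<\epsilon P\,e_P(Y)$.

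For two distinct curves $Y,Y'$ of this kind we claim that
\begin{equation}\label{gap}
P\,e_P(Y)e_P(Y')\le w_1\bigl(h_P(Y)+h_P(Y')\bigr).
\end{equation}
The pairs $(\eta_j,\eta'_{j'})$ are distributed among the components of
$Y\times_{\Aff^1}Y'$. Consider a component of degree $n''$ over $\Aff^1$ that
contains a pair with $e_j,e'_{j'}>0$. By Lemma~\ref{diag}(b), some $\Phi$ is a
non-zero rational function on it. This function has at most
$n''(h_P(Y)+h_P(Y'))$ poles. By Lemma~\ref{diag}(a), each pair on the
component contributes at least $P\min(e_j,e'_{j'})\ge Pe_je'_{j'}/w_1$ zeros.
Summing over the components gives~\eqref{gap}.

Suppose that $Y$ is $P$-bad and $Y'$ is $(P+1)$-bad. We have $h_P\le h_{P+1}$
and $e_{P+1}\le2e_P$. So both curves satisfy $P^2\le h_P<4\epsilon Pe_P$. If
$Y\ne Y'$, then~\eqref{gap} gives
\[
\frac1{w_1}<4\epsilon\left(\frac1{e_P(Y)}+\frac1{e_P(Y')}\right)
<\frac{32\epsilon^2}P=\frac1{w_1}.
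\]
Hence $Y=Y'$. If there were a $P$-bad curve for every large $P$, a single
curve $Y$ would be $P$-bad for all large $P$. Then $e_P(Y)>P/\epsilon$ would
be unbounded, and some $\eta_j$ would equal $y^1$. This contradicts
Lemma~\ref{nonalg}.
\end{proof}

\section{Tubes around the leaf}\label{stube}

\subsection{Statement}
In this section $P$ is large, and $v$ is either archimedean or outside $S$. At
an archimedean place choose $\varrho_v>\max(1,|a_1|_v,\dots,|a_l|_v)$. At a
finite place take $\varrho_v$ from Lemma~\ref{gfun}. Put $\eta=1/(24rd^2)$ and
$\rho_j=\varrho_v\theta^{-j}$, where $\theta$ and the other parameters are
given by the table
\[
\begin{array}{l|c|c|c|c}
 & M & \theta & R & H_v\\ \hline
v\text{ archimedean} & e^P & 1/2 & P & P^2\log P\\
v\notin S & p & p^{-\eta/p} & p^{-1/(p-1)}\rho_6^{-r}
 & (p+P^2/p)\log p
\end{array}
\]
The norms of $\Gamma_0^{\pm1}$ on $|z|\ge\rho_1$, and of $e^{\pm tQ}$ on
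$|t|\le R$, $|z|\le\rho_5$, are at most $M^C$. At a finite place this follows
from Lemma~\ref{gfun} and from $|tQ|<p^{-1/(p-1)}$. At such a place we also
have $\rho_6\le p^{C/p}$.

Let $I=\{0,1\}$ if $v=v_0$, and $I=\{0\}$ otherwise.

\begin{proposition}\label{tube}
There are constants $C_1,C_2,C_3$, independent of $v$ and $P$, with the
following property. Put $\delta=1/C_1$ for archimedean $v$ and
$\delta=p^{-C_1}$ for $v\notin S$, and let
\[
\cD=\{(t,\alpha)\in\C_v\times\C_v^k:\ |t|\le R,\ |\alpha|\le M^{-C_2}\}.
\]
There are an analytic function $\tau$ on $\cD$ and an analytic map
$x(t,\alpha)$ to $\cV$, defined on the parts $|t-i|\le\delta$, $i\in I$, of
$\cD$, such that
\begin{enumerate}
\item[(a)] on these parts the projection $y^i(t,\alpha)$ of $x(t,\alpha)$ to
$V_i$ is defined, $y^i(t,0)=y^i(t)$, and $|\tau|\ge1/C_3$;
\item[(b)] for $|t-i|=\delta$, the map $\alpha\mapsto
u=y^i(t,\alpha)-y^i(t)$ has an analytic inverse, sending $0$ to $0$, on
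$|u|\le M^{-C_3}$;
\item[(c)] for $f\in\cA_P$, the function $\tau\cdot f(t,x(t,\alpha))$ is the
restriction of a single analytic function on $\cD$, bounded by $e^{C_3H_v}$.
\end{enumerate}
\end{proposition}

We perturb the system separately inside and outside a circle and glue the
results. The curves $t\mapsto x(t,\alpha)$ will not in general be isostokes.
This freedom lets us make them single-valued and regular at $t=0$.

\subsection{The gluing equation}
We work in the algebra $\fB$ of the annulus $\rho_2\le|z|\le\rho_4$, with
coefficients that are power series in $t$ normed at radius $R$. Consider
triples $\omega=(\xi,\epsilon_\inn,\epsilon_\out)$ of traceless matrices with
\[
\xi,\ z\xi'\in\fB,\qquad
\epsilon_\inn\in\fB_++\sum_i\frac{E_i}{z-a_i},\qquad \epsilon_\out\in\fB_- .
\]
The $E_i$ do not depend on $z$. The norm of $\omega$ is the largest of the
norms of $\xi$, $z\xi'$, $(\epsilon_\inn)_+$, the $E_i$ and $\epsilon_\out$.
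Put
\[
J=e^{tQ}e^\xi\Gamma_0^{-1},\qquad a_\inn=A^0+\epsilon_\inn,\qquad
a_\out=tQ'+\Lambda/z+\epsilon_\out .
\]
We want $J[a_\inn]=a_\out$, that is,
\begin{equation}\label{glue}
e^\xi\bigl[\Lambda/z+\Gamma_0^{-1}\epsilon_\inn\Gamma_0\bigr]
-\Lambda/z-e^{-tQ}\epsilon_\out e^{tQ}=0 .
\end{equation}
Write the left side as $\cL\omega+\mathcal N(\omega)$, with linear part
\[
\cL\omega=\xi'-[\Lambda,\xi]/z+\Gamma_0^{-1}\epsilon_\inn\Gamma_0
-e^{-tQ}\epsilon_\out e^{tQ}.
\]
On a ball of radius $\lambda\le M^{-C}$ the map $\mathcal N$ is analytic, with
Lipschitz constant at most $M^C\lambda$.

\begin{lemma}\label{inverse}
The operator $\cL$, with values in the traceless elements of $\fB$, has a
right inverse $\mathcal R$ of norm at most $M^C$.
\end{lemma}

\begin{proof}
Let $f\in\fB$ be traceless, and let $f_{-1}$ be its coefficient of $z^{-1}$.
The image of $(0,0,-f_{-1}/z)$ has the same coefficient of $z^{-1}$. After
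subtracting it, we may assume that $f_{-1}=0$. Split $f=f_<+f_0+f_>$ according
to the ranges $j<-m$, $|j|\le m$, $j>m$ of the exponent of $z$. Put
\[
\epsilon_\inn=(\Gamma_0f_>\Gamma_0^{-1})_+,\qquad
\epsilon_\out=-(e^{tQ}f_<e^{-tQ})_-,
\]
and solve $\xi'-[\Lambda,\xi]/z=f_0$ termwise. This requires division by the
eigenvalues of $j-\ad\Lambda$ for $0<|j|\le m+1$. They are non-zero rational
numbers with bounded denominator, so their inverses have absolute value at
most $Cm$ at every place.

The difference $f-\cL\omega$ is the sum of conjugates of
$(\Gamma_0f_>\Gamma_0^{-1})_-$ and $(e^{tQ}f_<e^{-tQ})_+$. The norm of the
first is attained on the inner circle, where $f_>$ has norm at most
$\theta^{2m}\|f\|$. The second is treated in the same way on the outer circle.
Thus, including the first step, the error operator has norm at most
$M^C\theta^{2m}$. This is at most $1/2$ for some $m\le C\log
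M/\log(1/\theta)\le M^{C'}$. A geometric series now gives $\mathcal R$.
\end{proof}

Suppose that~\eqref{glue} holds and that, at some value of the parameters,
\begin{equation}\label{fact}
\Gamma J=F,\qquad \Gamma\in1+\fB_-,\quad F\in\fB_+ .
\end{equation}
Since $\det J=1$, both factors have determinant one. The matrix
$\Gamma[a_\out]=F[a_\inn]$ has non-negative part $t(\Gamma Q'\Gamma^{-1})_+$
and negative part
\[
\sum_i\frac{F(a_i)(A_i^0+E_i)F(a_i)^{-1}}{z-a_i}.
\]
So it defines a point $x\in\cV$, with
$g\equiv\Gamma(\operatorname{diag}\Gamma)^{-1}$ modulo $z^{-r}$. For $t\ne0$
its formal solution is
\begin{equation}\label{product}
\hG=\Gamma\,\hG_\out,
\end{equation}
where $\hG_\out$ is the formal solution of $a_\out$. For $\omega=0$ we recover
the leaf.

\subsection{Transversal directions}
An element of $\ker\cL$ is determined by three free data: $\epsilon_\inn$, the
constant term of $\xi$, and the terms of $\epsilon_\out$ of degree $\le-2$.
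Indeed, the coefficient of $z^{-1}$ in $\cL\omega=0$ determines the remaining
term of $\epsilon_\out$, and the other coefficients determine the rest of
$\xi$.

Call $\omega\in\ker\cL$ \emph{elementary} if these data do not depend on $t$
and have finitely many non-zero terms, all with rational coefficients. An
elementary $\omega$ is a power series in $t$ over $K((1/z))$, independent of
$v$ and $P$. A fixed one has norm at most $M^C$. To see this, note that the
terms $\Gamma_0^{-1}\epsilon_\inn\Gamma_0$ and $e^{-tQ}\epsilon_\out e^{tQ}$
have such a bound on the larger annulus $\rho_1\le|z|\le\rho_5$. Solving for
$\xi$ loses a factor $C|j|$ in degree $j$, and $|j|\theta^{|j|}\le M^C$.

Now take $v=v_0$ and $t=1$. The construction above, applied to first order,
gives a continuous linear map from $\ker\cL$ to the tangent space of $\cV$ at
$x(1)$. This map is surjective. Given a tangent vector with components $\dot
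g$ and $\dot A$, let $\chi$ be the traceless part of $\dot gg^{-1}$, truncated
modulo $z^{-r}$. Over the dual numbers put
\begin{gather*}
\Gamma=(1+\epsilon\chi)\Gamma_1,\qquad J=\Gamma^{-1}F_1,\\
a_\out=\Gamma^{-1}[A+\epsilon\dot A],\qquad
a_\inn=F_1^{-1}[A+\epsilon\dot A].
\end{gather*}
These data have the required form, satisfy~\eqref{glue}, and give back the
tangent vector.

The elementary solutions span a dense subspace at $t=1$. So we can fix
elementary $\omega_1,\dots,\omega_k$ whose images form a basis of the tangent
space of $V_1$ at $y^1(1)$. Their images at a general $t$ are holomorphic on
$\C\setminus\Theta$, so they are transversal to the $T$-orbit for all but a
discrete set of $t$. Hence the determinant $\mathfrak j(t)$ of their images in
$V_0$ is a non-zero germ at $t=0$. By~\eqref{iter} its Taylor series lies in
$K[[t]]$ and is the same at every place.

\subsection{Proof of parts (a) and (b)}
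For $|\alpha|\le M^{-C_2}$ the contraction principle solves
\[
\omega=\sum_j\alpha_j\omega_j-\mathcal R\,\mathcal N(\omega).
\]
The solution is analytic in $\alpha$ and satisfies~\eqref{glue}. It has norm
at most $M^C|\alpha|$, and its linear part is $\sum\alpha_j\omega_j$. We thus
get a loop $J(t,\alpha)$ on all of $\cD$, with $\|J^{\pm1}\|\le M^C$.

Take $C_1,C_2$ large and $|t-i|\le\delta$, $i\in I$. Then $\Gamma_iJF_i^{-1}$
is close to $1$ (here $F_0=1$). So~\eqref{iter} gives a
factorization~\eqref{fact}, and hence $x(t,\alpha)$, which is close to $x(i)$.
At a finite place it is congruent to $x(0)$. Thus $y^i(t,\alpha)$ is defined
and bounded. The bound on $\tau$ is checked in \S\ref{sfred}.

At an archimedean place, the Jacobian of $\alpha\mapsto y^i(t,\alpha)$ at
$\alpha=0$ is a fixed non-zero function of $t$. We choose $\delta$ so that it
has no zero on $|t-i|=\delta$. At $v\notin S$, Cauchy's inequality bounds
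$\mathfrak j$ by $p^C$ on a disc of radius $p^{-C}$, and its first non-zero
coefficient is a unit. Hence $|\mathfrak j(t)|=|t|^{\ord\mathfrak j}$ on
$|t|=\delta$ if $C_1$ is large. In both cases we have a bounded analytic map
on a polydisc of radius $M^{-C_2}$, with Jacobian at least $M^{-C}$ at the
centre. The inverse function theorem gives (b).

\subsection{Proof of part (c)}\label{sfred}
For a row vector $f$ of Laurent series put
\[
\cH f=\bigl((fJ)_+J^{-1}\bigr)_- ,
\]
and let $\cK$ be the restriction of $\cH$ to series with negative exponents.
Use the basis of coordinate vectors multiplied by $(z/\rho_3)^j$. If $f$ is a
basis vector, then $(fJ)_+$ has norm at most $M^C$ on $|z|=\rho_3$, hence on
$|z|=\rho_2$. So the coefficient of $(z/\rho_3)^{-j}$ in $\cH f$ is at most
$M^C\theta^j$.

Let $\mathsf Z$ be a matrix with entries of absolute value at most $1$. Let it
map the basis vectors with $-2P\le j<0$ to the span of those with $0\le j<P$,
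and kill the others. The entries of $\cK-\cH\mathsf Z$ again have the bound
$M^C\theta^j$. (At an archimedean place we use $P\le M$.) The Fredholm series
of this operator converges; see~\cite{Serre} for finite $v$. In a principal
minor of size $n$ the indices $j$ add up to at least $n^2/(2N)$. So the $n$-th
term of the series is at most $M^{Cn}\theta^{n^2/(4N)}$, and
\begin{equation}\label{fred}
\log|\det(1-\cK+\cH\mathsf Z)|\le C\,\frac{(\log M)^2}{\log(1/\theta)}
\le C'H_v\qquad\text{on }\cD .
\end{equation}

Put $\tau_1=\det(1-\cK)$. Suppose that the factorization~\eqref{fact} exists.
For every polynomial row vector $f$, the series $f\Gamma J$ has no negative
part. Hence $\cH(f\Gamma)=(f\Gamma)_-$. The map $f\mapsto(f\Gamma)_+$ is
unipotent, so we can define $\mathsf A$ by $\mathsf
A(f\Gamma)_+=(f\Gamma)_-$. Then $(1-\cK)\mathsf A=\cH$ on polynomials, and
\[
\det(1-\cK+\cH\mathsf Z)=\tau_1\det(1+\mathsf A\mathsf Z).
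\]
The coefficients of $\det(1+\mathsf A\mathsf Z)$, as a polynomial in $\mathsf
Z$, are up to sign the minors of the relevant block of $\mathsf A$. They
include all maximal minors of $\mathbf T_n(\Gamma)$ for $n\le P$, and the
entries of the first $2P$ coefficients of $\Gamma$. Returning to the basis
$z^j$ costs a factor of at most $\rho_3^{CP^2}\le e^{C'H_v}$. By~\eqref{fred}
and Cauchy's inequality, the product of $\tau_1$ with any of these minors is
the restriction of an analytic function on $\cD$ bounded by $e^{CH_v}$. The
same argument applies to the transposes of $J^{-1}$ and $\Gamma^{-1}$, with a
determinant $\tau_2$.

By~\eqref{product},
\[
(3n)!\,t^{3cn}\,\mathbf T_n(\hG)=\mathbf T_n(\Gamma)\,U,
\]
where $U$ is a square matrix of size $3Nn$. Its entries are the first $3n$
coefficients of $\hG_\out$, multiplied by $(3n)!\,t^{3cn}$. By
Lemma~\ref{heights} they are analytic on $\cD$. They are bounded by $e^{CP\log
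P}$ at an archimedean place, and by $\rho_2^{CP}\le p^{C'P/p}$ at a finite
place. So the minors of $U$ are at most $e^{CH_v}$. The Cauchy--Binet formula
now shows that $\tau_1\tau_2$ times any Pl\"ucker coordinate of index $\le P$
extends to $\cD$ with the bound $e^{CH_v}$.

The coordinates of $x(t,\alpha)$ are fixed polynomials in $t$ and in finitely
many coefficients of $\Gamma$ and $a_\out$. So (c) holds with
$\tau=(\tau_1\tau_2)^{c_2}$, for a sufficiently large constant integer $c_2$.

It remains to bound $\tau$ from below near $t=i$. At $(t,\alpha)=(0,0)$ we
have $J=\Gamma_0^{-1}$ and $\cK=0$. The entries of $\cK$ are bounded by
$\|J-\Gamma_0^{-1}\|\,\|J^{-1}\|\,\theta^j$, so $\tau_1$ is close to $1$ for
$|t|\le\delta$. At $v=v_0$ and $(t,\alpha)=(1,0)$, the operator $1-\cK$ is the
composition of $f\mapsto(fJ)_-$ and $f\mapsto(fJ^{-1})_-$. Both are
invertible, because $J=\Gamma_1^{-1}F_1$ and $J^{-1}=\Gamma_0e^{-Q}$. So
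$\tau_1(1,0)\ne0$, and $\tau_1$ is continuous in $J$. The same holds for
$\tau_2$. This proves Proposition~\ref{tube}.

\section{Proof of Theorem~\ref{main}}\label{sproof}

\subsection{The height of one jet}
Let $n_*$ be the number of forms $\ell_{i,s,\beta}$, $i=0,1$, of level $<B$.
It grows polynomially in $L$, so we may assume that $\log n_*\le L$. Let
$\ell$ be one of these forms. Consider linear combinations $\sigma$ of at most
$n_*$ products of $L$ elements of $\cA_P$, with coefficients in $\C_v$ of
absolute value at most $1$. Define $\|\ell\|_v$ as the supremum of
$|\ell(\sigma)|_v$ over those $\sigma$ that are killed by all forms of smaller
level, at both points. We write $C_\mu$ for constants that may also depend on
$\mu$. Note that $s\le Bw_0\le C_\mu LP^2$.

\begin{lemma}\label{onejet}
For $\ell=\ell_{i,s,\beta}$ we have
\[
\sum_vd_v\log\|\ell\|_v\le-\frac{s\log P}{4d^2}+CLP^2\log P+C_\mu LP^2 .
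\]
\end{lemma}

\begin{proof}
We first record the trivial estimates. By~\eqref{size}, \eqref{forms},
Lemma~\ref{taylor} and Cauchy's inequality,
\begin{equation}\label{triv}
\log\|\ell\|_v\le CLP^2\log P+Cs\qquad(v\in S).
\end{equation}
If $v\notin S$ and $p>Cw_0$, then $\bar y^i$ is $v$-integral, and
$\|\ell\|_v\le1$. If $i=1$ and $v\notin S$, then $|\bar y^1|\le1$ on the disc
$|t-1|\le p^{-1/(p-1)}$. So
\begin{equation}\label{triv1}
\log\|\ell\|_v\le\frac{s\log p}{p-1}\qquad(i=1,\ v\notin S).
\end{equation}

Now we use the tubes. Let $\sigma$ be killed by all forms of smaller level.
Replacing $\bar y^i$ by $y^i$ in~\eqref{forms} substitutes
$u+O((t-i)^{w_i+1})$ for $u$. This preserves both the vanishing conditions and
the value $\ell(\sigma)$. So we may use the true leaf. Put $b=|\beta|$ and
\[
(s_0,s_1)=\bigl(s,\lceil s/2d\rceil\bigr)\ \text{ if }i=0,\qquad
(s_0,s_1)=(2ds,s)\ \text{ if }i=1 .
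\]
Then every derivative of $\sigma$ in $u$ of order at most $b$ vanishes on the
leaf to order at least $s_0$ at $t=0$, and to order at least $s_1$ at $t=1$.

By Proposition~\ref{tube}(c), the function $\tau^L\sigma(t,x(t,\alpha))$
extends to $\cD$ with the bound $e^{CLH_v}$. Let $\Sigma$ be its Taylor
polynomial of degree $b$ in $\alpha$. It has a bound of the same form, on the
polydisc of half the radius in $\alpha$. It is divisible by $t^{s_0}$, and for
$v=v_0$ also by $(t-1)^{s_1}$. The maximum principle on $|t|\le R$ bounds the
quotient.

Fix $t$ with $|t-i|=\delta$. The coefficient of $u^\beta$ in
$\sigma(t,y^i(t)+u)$ equals the coefficient of $u^\beta$ in $\tau^{-L}\Sigma$,
with $\alpha$ expressed through $u$. By Proposition~\ref{tube}(a),(b),
extracting this coefficient costs a factor of at most $C^LM^{Cb}$. Cauchy's
inequality in $t$ now gives
\begin{align}
\log\|\ell\|_v&\le-s\log R+CLH_v+CB\log M &&(i=0),\label{s0}\\
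\log\|\ell\|_{v_0}&\le-(s_0+s_1)\log P+CLH_{v_0}+C_\mu LP^2
&&(i=0,1).\label{s1}
\end{align}
Here~\eqref{s0} holds for archimedean $v$ and for $v\notin S$.

We sum over places, using $\log w_0\le\log P+C_\mu$ and
\[
\sum_{p\le x}\frac{\log p}{p-1}=\log x+O(1),\qquad
\sum_{p\le x}\log p=O(x).
\]
For $i=1$, the main term of~\eqref{s1} contributes at most $-2s\log P$, since
$d_{v_0}\ge1/d$. The places in~\eqref{triv1} with $p\le Cw_0$ contribute at
most $s\log P+C_\mu s$. With~\eqref{triv} this proves the lemma for $i=1$.

For $i=0$, the main terms at the archimedean places contribute at most
\[
-s\left(1+\frac1{2d^2}\right)\log P.
\]
For $v\notin S$ we have
\[
-\log R=\frac{\log p}{p-1}+r\log\varrho_v+\frac{\log p}{4d^2p}.
\]
By Lemma~\ref{gfun}, the main terms at these places with $p\le Cw_0$
contribute at most
\[
s\left(1+\frac1{4d^2}\right)\log P+C_\mu s .
\]
Over the same places $\sum d_vH_v\le P^2\log P+C_\mu P^2$ and $B\sum d_v\log
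M\le C_\mu LP^2$. At the finite places of $S$ we use~\eqref{triv}. Adding up
proves the lemma.
\end{proof}

\subsection{The determinant}
Take $P$ and $L$ as in Proposition~\ref{interp}. List all forms of level $<B$,
at both points, in order of non-decreasing level. Delete each form that is, on
$W$, a linear combination of its predecessors. Let $\ell_1,\dots,\ell_n$ be
the remaining forms. Choose products $f_1,\dots,f_n$ of $L$ elements of
$\cA_P$ such that
\[
\Delta=\det\bigl(\ell_j(f_{j'})\bigr)\in K\setminus\{0\}.
\]

Fix $v$. Change the basis $f_{j'}$ by a matrix that is unitary at an
archimedean place, and integral with unit determinant at a finite place, so
that the $j$-th new vector is killed by $\ell_1,\dots,\ell_{j-1}$. This vector
is then killed by all forms preceding $\ell_j$, including the deleted ones.
Hence $|\Delta|_v\le\prod_j\|\ell_j\|_v$. Let $\bar s$ be the average of the
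index $s$ over $\ell_1,\dots,\ell_n$. The product formula and
Lemma~\ref{onejet} give
\begin{equation}\label{upper}
\bar s\le\left(C+\frac{C_\mu}{\log P}\right)LP^2 .
\end{equation}

Let $n_\beta=\binom{B+k-1}k$ be the number of multi-indices with $|\beta|<B$.
By Proposition~\ref{interp},
\[
n\ge\sum_{|\beta|<B}w_1(B-|\beta|)=w_1\binom{B+k}{k+1}
\ge\frac{Bw_1}{k+1}\,n_\beta .
\]
Put $s_*=\lfloor Bw_1/(4k+4)\rfloor$. At most $2s_*n_\beta\le n/2$ forms have
$s<s_*$. So, for large $L$,
\[
\bar s\ge\frac{s_*}2\ge\frac{\mu LP^2}{20(k+1)} .
\]
Choose first $\mu$ large in terms of $C$ and $k$, then $P$ large in terms of
$\mu$, and then $L$. The last inequality contradicts~\eqref{upper}. This
proves Theorem~\ref{main}.

\section{The Painlev\'e equations}\label{spainleve}

We shall use Theorem~\ref{main} in the following form: at a non-zero algebraic
$t\notin\Theta$, some element of $\Qbar[\cV]^T$ takes a transcendental value
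at $x(t)$. Indeed, otherwise the slice coordinates of $x(t)$ would be
algebraic, by~\eqref{roots}. For $N=2$ and $Q=z\sigma_3$,
equation~\eqref{ode} reads
\begin{equation}\label{ode2}
t\,\partial_tA_i=\Bigl[\,ta_i\sigma_3+\sum_jA_j-\Lambda,\ A_i\Bigr],
\end{equation}
and the diagonal part of $\sum_jA_j$ is $\Lambda$.

\subsection{Proof of Corollary~\ref{corV}}
A Fuchsian system of rank two over $\Qbar$, with at most three singular points
and rational exponents, is solved by hypergeometric functions with rational
parameters or by integrals of algebraic functions. This gives condition (b). A
proper closed subgroup of $SL(2)$ containing $T$ consists of upper triangular,
lower triangular or monomial matrices. This gives (c).

From~\eqref{ode2} we get $h'=\tr(\sigma_3A_2)$, and so $h-th'=\tr(A_1A_2)$.
Suppose that $t$, $h(t)$ and $h'(t)$ are algebraic. Then the diagonal entries
of $A_1$ and $A_2$ are algebraic. Put $p_{ij}=(A_i)_{12}(A_j)_{21}$. Since
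$\det A_i$ does not depend on $t$, the numbers $p_{11}$ and $p_{22}$ are
algebraic. The sum $p_{12}+p_{21}$ is algebraic because $\tr(A_1A_2)$ is. Also
$p_{12}p_{21}=p_{11}p_{22}$. So all $p_{ij}$ are algebraic. With the diagonal
entries they generate the invariants, which contradicts the theorem.

For the second statement take
\[
A_2^0=-A_1^0=\frac{\gamma'}2\begin{pmatrix}-1&1\\-1&1\end{pmatrix},\qquad
\Gamma_0=1+A^0_2\log(1-1/z).
\]
The monodromy is unipotent and fixes neither coordinate axis, so the
hypotheses hold. The matrix $\Gamma_t$ has the jump $e^{tx\sigma_3}(1+2\pi
iA_2^0)e^{-tx\sigma_3}$ across $(0,1)$. This is the Riemann--Hilbert problem
of the kernel $\gamma'\sinh t(x-y)/(x-y)$. By~\cite{JMMS,DIZ} it is solvable
where the Fredholm determinant of this kernel is non-zero, and $h(t)/t$ is the
logarithmic derivative of the determinant. It remains to put
$\gamma'=-i\gamma$ and to replace $t$ by $it$.

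\subsection{Proof of Corollary~\ref{corIII}}
Put
\[
s=-\tfrac12t\phi'-t\sinh\phi,\qquad n_\pm=(\kappa\pm s)e^{\pm\phi}.
\]
Equation~\eqref{piii} gives $s'=n_+-n_-$ and $tn_\pm'=\pm2s(t-n_\pm)$. Define
\[
U=s\sigma_2,\qquad V=\frac{n_++n_-}2\,\sigma_3+\frac{n_+-n_-}{2i}\,\sigma_1 .
\]
Then
\begin{equation}\label{uv}
U'=[\sigma_3,V],\qquad tV'=t[\sigma_3,U]+[U,V].
\end{equation}
This is~\eqref{ode2} for the poles $\pm1$, the residues $(U\pm V)/2$ and
$\Lambda=0$. We have $U(0)=0$, and $V(0)$ has eigenvalues $\pm\kappa$. A
holomorphic solution of~\eqref{uv} with $U(0)=0$ is determined by $V(0)$, as
one sees from the recursion for its Taylor coefficients. So our solution is
the leaf issuing from the Fuchsian system with
\[
\Gamma_0=\left(\frac{z-1}{z+1}\right)^{V(0)/2}.
\]

This matrix is algebraic, so (b) holds. Condition~\eqref{nonres} holds because
$\kappa\notin\Z$. The monodromy is generated by
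\[
e^{\pi iV(0)}=\cos\pi\kappa+
i\sin\pi\kappa\,\bigl(\cosh\phi(0)\,\sigma_3-i\sinh\phi(0)\,\sigma_1\bigr).
\]
Since $\sinh2\phi(0)\ne0$, this matrix is neither triangular nor monomial. So
(c) holds.

Let $\phi$ continue analytically to $t\ne0$. The linear equation
$\partial_tF_t=(z\sigma_3+U/t)F_t$ shows that $F_t$, and hence $\Gamma_t$, has
no pole there. Thus $t\notin\Theta$. If $t$, $e^{\phi(t)}$ and $\phi'(t)$ were
all algebraic, then so would be $U(t)$ and $V(t)$. This contradicts
Theorem~\ref{main}.

\end{document}
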